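\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[width=15cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
\uppercase{\textbf{Quadratic controllability beyond all Lie brackets: the Burgers and Navier--Stokes equations with one scalar control}}
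\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Burgers equation on an interval and the Navier--Stokes equations on the two- and three-dimensional tori, driven by one scalar control through a fixed spatial profile. We construct smooth profiles for which these systems are small-time locally null-controllable, with controls small in every Sobolev space, although infinitely many directions are missed by the linearized system and by all iterated Lie brackets. For the Burgers equation the cost is exactly quadratic, which answers a question of Beauchard and Marbach. With a profile in $H^{-s}$, where $s>0$ is arbitrary, we also obtain global null-controllability in arbitrarily small time. The proofs rest on a frequency test for the quadratic expansion and on multiscale profiles that satisfy it.
\end{abstract}

\setcounter{tocdepth}{1}
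\tableofcontents

\section{Introduction}

This article concerns the exact null-controllability of the viscous Burgers equation
\begin{equation}\label{eq:burgers}
\partial_t y-\partial_x^2y+y\partial_xy=u(t)\mu(x)\quad\text{on }(0,1),\qquad y(t,0)=y(t,1)=0,
\end{equation}
and of the incompressible Navier--Stokes equations
\begin{equation}\label{eq:ns}
\partial_t y-\Delta y+(y\cdot\nabla)y+\nabla p=u(t)\mu(x),\qquad \operatorname{div}y=0\quad\text{on }\T^d,\quad d\in\{2,3\}.
\end{equation}
The profile $\mu$ is fixed once and for all. The only control is the real function $u$.

Suppose that $\mu$ is smooth and that its $k$-th Fourier coefficient vanishes. Perrin \cite{P} attaches to \eqref{eq:burgers} a sequence of quadratic Lie brackets $(a_k^n(\mu))_{n\geq1}$. He proves that the first nonzero one prevents small-time local null-controllability with regular controls, and that it can have any order $n\geq2$. The order $n=1$ is treated in a companion paper described in \cite{P}. This raises the question of whether a lost direction can ever be recovered in this equation. We show that infinitely many can be recovered at once, even when all brackets vanish along them, and that the mechanism extends to \eqref{eq:ns}. In short, our results are as follows.

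\begin{theorem}
There are smooth profiles for which \eqref{eq:burgers} and \eqref{eq:ns} are small-time locally null-controllable, with controls small in every Sobolev space, although the Lie algebra of the system, evaluated at $0$, is orthogonal to an infinite-dimensional subspace. For every $s>0$, there are also profiles in $H^{-s}$ for which these equations are globally null-controllable in arbitrarily small time.
\end{theorem}

\subsection{Functional setting}

Let $\T=\R/2\Z$. We extend functions on $(0,1)$ to odd functions on $\T$, and regard \eqref{eq:burgers} as the case $d=1$. The space $H\subset L^2(\T^d)$ consists of the real odd functions if $d=1$, and of the real divergence-free fields with zero mean if $d\geq2$. Its scalar product and norm are $\langle\cdot,\cdot\rangle$ and $\Vert\cdot\Vert$. We put $A=-\Delta$ and $H^s=D(A^{s/2})$. For $d=1$, we write $\varphi_k(x)=\sin(k\pi x)$ and $\lambda_k=(k\pi)^2$. We denote by $F_N$ the space of elements of $H$ whose Fourier modes $e^{\ii\pi k\cdot x}$ satisfy $|k|_\infty\leq N$.

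Define the strain $\cS\varphi=\frac12\varphi'$ if $d=1$, and $\cS\varphi=\frac12(\nabla\varphi+\nabla\varphi^{\mathsf T})$ if $d\geq2$. It is traceless if $d\geq2$, and $\Vert\varphi\Vert\leq C\Vert\cS\varphi\Vert$ in all cases. Both systems read
\begin{equation}\label{eq:sys}
\partial_ty+Ay+B(y,y)=u(t)\mu,\qquad\text{where}\quad -\langle B(y,z),\varphi\rangle=\int_{\T^d}y\cdot(\cS\varphi)z\dd x .
\end{equation}
Any other positive viscosity reduces to this one by a scaling that leaves $\mu$ unchanged.

Initial data are taken in $E$, where $E=H$ if $d\leq2$ and $E=H^1$ if $d=3$. Most estimates are made in $X=H^{7/4}$. It embeds in the space $\cW$ of elements of $H$ with absolutely convergent Fourier series. All our profiles belong to $H^{-1/8}$, and all our trajectories are mild solutions, continuous with values in $\cW$ for $t>0$. Our Fourier convention on $\R$ is $\hat v(\nu)=\int v(t)e^{-\ii\nu t}\dd t$.

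\subsection{Power series expansion}

The linear and quadratic terms of the expansion of $y$ with respect to $u$ are
\[
y_1(t)=\int_0^te^{-(t-s)A}\mu\,u(s)\dd s,\qquad y_2(t)=-\int_0^te^{-(t-s)A}B(y_1(s),y_1(s))\dd s .
\]
An eigenfunction of $A$ that is orthogonal to $\mu$ is also orthogonal to $y_1$, and is called a \emph{lost direction}. If $d\geq2$, all eigenvalues are multiple, so every profile loses infinitely many directions.

For real $\nu,\nu'$ and smooth $\varphi\in H$, we introduce the \emph{quadratic symbol}
\begin{equation}\label{eq:symbol}
G_\varphi(\nu,\nu')=\int_{\T^d}Y(\nu)\cdot(\cS\varphi)Y(\nu')\dd x,\qquad Y(\nu)=(\ii\nu+A)^{-1}\mu .
\end{equation}
The dot product is bilinear. The number $G_\varphi(\nu,-\nu)$ is real and even in $\nu$. It measures the mean drift along $\varphi$ produced by a control oscillating at frequency $\nu$.

\subsection{Controllability notions}

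\begin{definition}
Let $\sigma\in\mathbb N$. System \eqref{eq:sys} is \emph{small-time locally null-controllable (STLC) with controls small in $H^\sigma$} if, given $T>0$ and $\eta>0$, every $y_0$ in some neighborhood of $0$ in $E$ can be steered to $y(T)=0$ by a control with $\Vert u\Vert_{H^\sigma(0,T)}\leq\eta$.
\end{definition}

When $\mu\in D(A^\infty)$, the \emph{Lie brackets} of the system are the iterated brackets of the polynomial vector fields $f_0(y)=-Ay-B(y,y)$ and $f_1(y)=\mu$ on $D(A^\infty)$, evaluated at $y=0$.

\subsection{Detailed results}

\begin{theorem}[Burgers equation]\label{thm:burgers}
Let $q\geq2$, and let $K$ be the set of positive integers divisible neither by $q$ nor by $q+1$. Let $P_\cK$ be the orthogonal projection onto the closed span $\cK$ of $(\varphi_k)_{k\in K}$. There exists $\mu\in D(A^\infty)$ with the following properties.
\begin{enumerate}
\item One has $\langle\mu,\varphi_k\rangle=0$ if and only if $k\in K$.
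\item All Lie brackets are orthogonal to $\cK$.
\item For every $T>0$, there is $\delta>0$ such that every $y_0\in L^2(0,1)$ with $\Vert y_0\Vert\leq\delta$ is steered to $y(T)=0$ by a control $u\in C_c^\infty(0,T)$ satisfying
\[
\Vert u\Vert_{H^\sigma(0,T)}\leq C_{\sigma,T}\big(\Vert P_\cK y_0\Vert^{1/2}+\Vert y_0\Vert\big)\qquad\text{for all }\sigma\in\mathbb N .
\]
\end{enumerate}
\end{theorem}

The set $K$ contains $1,\dots,q-1$ and has density $\frac{q-1}{q+1}$, which can be made as close to $1$ as desired.

\begin{theorem}[Navier--Stokes equations]\label{thm:ns}
Let $d\in\{2,3\}$. There exists $\mu\in D(A^\infty)$ with the following properties.
\begin{enumerate}
\item The Lie brackets span the same space as $(A^l\mu)_{l\geq0}$. Its closure has infinite codimension.
\item For every $T>0$, there is $\delta>0$ such that every $y_0\in E$ with $\Vert y_0\Vert_E\leq\delta$ is steered to $y(T)=0$ by a control $u\in C_c^\infty(0,T)$ satisfying
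\[
\Vert u\Vert_{H^\sigma(0,T)}\leq C_{\sigma,\gamma,T}\Vert y_0\Vert_E^\gamma\qquad\text{for all }\sigma\in\mathbb N\text{ and }0<\gamma<\tfrac12 .
\]
\end{enumerate}
If $d=2$, the profile can be supported in any prescribed disc.
\end{theorem}

In both theorems the system is STLC with controls small in $H^\sigma$, for every $\sigma$. No exponent larger than $1/2$ is possible. Indeed, let $y_0=\eps\varphi$, where $\varphi$ is a unit lost direction with eigenvalue $\lambda$. Then $\langle y(T),\varphi\rangle=\eps e^{-\lambda T}+O((\eps+\Vert u\Vert_{L^\infty})^2)$, so $y(T)=0$ forces $\Vert u\Vert_{L^\infty}\geq c\sqrt\eps$.

\begin{theorem}[Global controllability]\label{thm:global}
Let $d\in\{1,2,3\}$ and $s>0$. There exists $\mu\in H^{-s}$ such that, for every $T>0$ and every $y_0\in E$, some control $u\in C_c^\infty(0,T)$ yields a solution of \eqref{eq:sys} on $[0,T]$ with $y(T)=0$. The second conclusion of Theorem \ref{thm:ns} also holds for this profile. If $d=1$, the lost directions have density one.
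\end{theorem}

\begin{remark}
These profiles are specially constructed. For \eqref{eq:burgers}, the obstructions of \cite{P} show that a smooth profile with a lost direction must satisfy infinitely many identities in order to be STLC in every $H^\sigma$. We do not know whether Theorem \ref{thm:global} holds for a smooth profile with lost directions, and we do not treat \eqref{eq:ns} in domains with boundary.
\end{remark}

\subsection{Proof strategy and comparison with previous results}

\subsubsection{Quadratic terms and Lie brackets}

For analytic systems in finite dimension, controllability requires that the Lie brackets span the state space \cite{Nagano}. With a scalar input, moreover, quadratic terms never restore small-time local controllability \cite{BM18}. Cubic terms can restore it, also for partial differential equations \cite{CC,Bournissou}.

The closest earlier results are those of Beauchard and Marbach \cite{BM20}, who found that quadratic terms can restore controllability in infinite dimension. For heat equations with nonlinearities designed for the purpose, they recover one lost direction with smooth controls, and infinitely many with controls in $H^{-s}$. They ask in \cite[Section 1.7]{BM20} whether any scalar-input system recovers infinitely many directions with smooth controls and quadratic cost. Theorem \ref{thm:burgers} shows that the Burgers equation does. The first positive quadratic result for a physical scalar-input equation is due to Beauchard, Marbach and Perrin \cite{BMP}. It concerns one lost mode of a bilinear Schr\"odinger equation, with $L^2$ controls.

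Theorems \ref{thm:burgers} and \ref{thm:ns} also show that the Lie algebra rank condition is not necessary for these equations, even when the profile and the controls are smooth.

\subsubsection{Proof strategy}

The idea of exploiting sign changes of a quadratic symbol at high frequency comes from \cite{BM20} and is also used in \cite{BMP}. In \cite{BM20} the symbol oscillates in $\log\nu$, as ours will. Here the nonlinearity is imposed, and three difficulties must be overcome.

First, all the brackets $a_k^n(\mu)$ must vanish, and so the symbol must decay faster than any power of $\nu$. We build $\mu$ from pieces with disjoint supports, none of which moves the lost directions by interacting with itself. The pieces are periodic trains of bumps if $d=1$, radial vortices if $d=2$, and straight jets if $d=3$. The jets are the Mikado flows of \cite{DS}. Two neighboring pieces interact only through their viscous tails. At their own length scale this interaction acts as a point stress, whose sign we can choose.

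Second, the single parameter $\nu$ must address about $N^d$ modes at a cost $e^{o(N^2)}$, so that dissipation can absorb the cost. Giving each mode its own frequency band would cost at least $e^{cN^d}$. Instead, we superpose all the modes in one band, and give each its own oscillation rate in $\log\nu$. A band of logarithmic width $L$ then carries almost $L^2$ modes, which is enough for $d\leq3$.

Third, the usual requirement $y_1(T)=0$ is unavailable when $d\geq2$, because the eigenvalues are too dense for the moment method. We use Gevrey pulses, whose linear residue is far smaller than their quadratic effect. A time iteration in the manner of Lebeau and Robbiano \cite{LR} (see also \cite{M26}) then gives exact controllability.

The rough profiles of Theorem \ref{thm:global} use the transfer from high to low frequencies familiar from convex integration \cite{DLS}. Their global use follows the spirit of Agrachev and Sarychev \cite{AS}.

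\subsubsection{Controllability of the Burgers and Navier--Stokes equations}

For $\mu\equiv1$, system \eqref{eq:burgers} is not STLC \cite{M18}, and the obstruction persists in any finite time \cite{NT}. Small-time global null-controllability is known when this force is complemented by two boundary controls \cite{Chapouly} or by one \cite{M14}.

For \eqref{eq:ns}, exact controllability is classical when the force is an arbitrary field supported in an open set \cite{FI}. Local null-controllability persists with one nonzero component \cite{CL}, which is still an arbitrary function of time and space. Finitely many scalar controls give approximate controllability and controllability in projections \cite{AS,Shirikyan}. We are not aware of an earlier exact controllability result for \eqref{eq:ns} with a single scalar control.

\subsection{Organization of the paper}

Section \ref{sec:test} gives a sufficient condition for STLC in terms of the symbol. Section \ref{sec:coding} explains how to encode many directions in one frequency band. Section \ref{sec:smooth} constructs the smooth profiles and proves Theorems \ref{thm:burgers} and \ref{thm:ns}. Section \ref{sec:rough} proves Theorem \ref{thm:global}. Standard estimates are gathered in Appendix \ref{sec:app}.

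Throughout, $n$ is a large integer, and
\[
L=L_n=6^n,\qquad N=\lfloor L^{3/5}\rfloor,\qquad \Omega_L=[e^{2L},e^{3L}],\qquad I_\omega=\{\nu\in\R:\ \big||\nu|-\omega\big|\leq\omega^{3/4}\}.
\]
The constants $c,C>0$ do not depend on $n$. On $F_N$, the norms of $H$, $X$ and $C^2$ are equivalent up to factors $L^C$.

\section{A quadratic test for controllability}\label{sec:test}

Let $\mu\in H^{-1/8}$. We consider a space $\cK$ of directions to be controlled quadratically, in one of two cases.
\begin{itemize}
\item[(I)] $\cK=H$.
\item[(II)] $d=1$ and $\cK$ is the closed span of $(\varphi_k)_{k\in K}$, where $\langle\mu,\varphi_k\rangle=0$ for $k\in K$ and $|\langle\mu,\varphi_k\rangle|\geq ce^{-Ck}$ for $k\notin K$.
\end{itemize}
We write $P_\cK$ and $P$ for the orthogonal projections onto $\cK$ and onto $\cK_N=\cK\cap F_N$.

\begin{theorem}\label{thm:test}
Assume that, for every large $n$, there is $m\in[1,\log L]$ such that every $\varphi\in\cK_N$ with $\Vert\varphi\Vert=1$ satisfies:
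\begin{itemize}
\item[\rm(H1)] $|G_\varphi(\nu,\nu')|\leq e^{L/10}\omega^{-m}$ for all $\omega\in\Omega_L$ and $\nu,\nu'\in I_\omega$;
\item[\rm(H2)] there is $\omega\in\Omega_L$ such that $G_\varphi(\nu,-\nu)\geq e^{-L/10}\omega^{-m}$ for all $\nu\in I_\omega$.
\end{itemize}
Then, for every $T>0$, every sufficiently small $y_0\in X$ is steered to $y(T)=0$ by a control $u\in C_c^\infty(0,T)$ such that $\Vert u\Vert_{C^\sigma}\leq C_{\sigma,\gamma,T}\Vert y_0\Vert_X^\gamma$ for all $\sigma\in\mathbb N$ and $0<\gamma<1/2$. In case {\rm(II)}, the value $\gamma=1/2$ is allowed.
\end{theorem}

Fix a Gevrey function $\chi\in C_c^\infty(0,1)$ with
\[
\chi\geq0,\qquad\chi(1/2)>0,\qquad\int\chi^2=1,\qquad\Vert\chi^{(l)}\Vert_{L^\infty}\leq C^{l+1}(l!)^{3/2}\quad(l\geq0).
\]
In particular, $|\hat\chi(\xi)|\leq Ce^{-c|\xi|^{2/3}}$.

\subsection{High-frequency pulses}

Set $\tau=e^{-L}$ and $\delta_L=\exp(-L^{5/2})$. For $\omega\in\Omega_L$, let $y^\omega$ be the linear response $y_1$ to the pulse $v_\omega(t)=\chi(t/\tau)\cos(\omega t)$, extended by zero for $t<0$. Put
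\[
Q_\omega(t)=-PB(y^\omega(t),y^\omega(t)),\qquad Z(\omega)=\frac{\omega^m}{\tau}\int_0^\tau Q_\omega(t)\dd t\in\cK_N .
\]

\begin{lemma}\label{lem:pulse}
For large $n$ and all $\omega\in\Omega_L$, one has $\Vert y^\omega(\tau)\Vert_X\leq\delta_L$ and $\sup_t\Vert Q_\omega(t)\Vert\leq Ce^{L/10}\omega^{-m}$. Moreover, the convex hull of $Z(\Omega_L)$ contains the ball of $\cK_N$ with center $0$ and radius $\frac14e^{-L/10}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \textit{The linear residue.} For $\lambda>0$, integrating by parts $l$ times gives
\[
\Big|\int_0^\tau e^{-\lambda(\tau-s)}v_\omega(s)\dd s\Big|\leq\lambda^{-1}C^{l+1}(l!)^{3/2}(\omega\tau)^{-l}.
\]
We have $\omega\tau\geq e^L$ and $A^{-1}\mu\in X$. Taking $l=\lceil L^2\rceil$ yields $\Vert y^\omega(\tau)\Vert_X\leq Ce^{-L^3/2}\leq\delta_L$.

\textbf{Step 2.} \textit{The size of the drift.} One has $\hat v_\omega(\nu)=\frac\tau2\hat\chi(\tau(\nu-\omega))+\frac\tau2\hat\chi(\tau(\nu+\omega))$ and $\tau\omega^{3/4}\geq e^{L/2}$. Hence
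\begin{equation}\label{eq:tail}
\Vert\hat v_\omega\Vert_{L^1}\leq C,\qquad\int_{\R\setminus I_\omega}\big(|\hat v_\omega|+|\hat v_\omega|^2\big)\dd\nu\leq\delta_L .
\end{equation}
Let $\varphi\in\cK_N$ be a unit vector. Since $\Vert Y(\nu)\Vert\leq C$, we have $|G_\varphi|\leq L^C$ on $\R^2$. The Fourier transform of $y^\omega$ in time is $\hat v_\omega Y$, so
\[
\langle Q_\omega(t),\varphi\rangle=\frac1{4\pi^2}\iint e^{\ii(\nu+\nu')t}\hat v_\omega(\nu)\hat v_\omega(\nu')G_\varphi(\nu,\nu')\dd\nu\dd\nu'.
\]
The bound on $Q_\omega$ follows from (H1), \eqref{eq:tail} and $\omega^m\leq e^{3L\log L}$.

\textbf{Step 3.} \textit{The convex hull.} By Plancherel's theorem,
\[
\int_0^\infty\langle Q_\omega(t),\varphi\rangle\dd t=\frac1{2\pi}\int_\R|\hat v_\omega(\nu)|^2G_\varphi(\nu,-\nu)\dd\nu .
\]
The times $t>\tau$ contribute $O(L^C\delta_L^2)$, by Step 1. Also $\int v_\omega^2=(\frac12+o(1))\tau$. For the frequency $\omega$ given by (H2), we deduce that $\langle Z(\omega),\varphi\rangle\geq\frac14e^{-L/10}$. This holds for every unit vector $\varphi$. As $Z$ is continuous, the convex hull of $Z(\Omega_L)$ is compact, and the separation theorem concludes the proof.
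\end{proof}

\subsection{The directions that are not lost}

The next lemma is a version of the moment method \cite{FR}.

\begin{lemma}\label{lem:linear}
In case {\rm(II)}, for $T\in(0,1]$ and $y_0\in H$, there is $u\in C_c^\infty(0,T)$ such that $e^{-TA}y_0+y_1(T)=e^{-TA}P_\cK y_0$ and $\Vert u\Vert_{C^\sigma}\leq C_\sigma T^{-\sigma}e^{C/T^2}\Vert y_0\Vert$ for all $\sigma$.
\end{lemma}

\begin{proof}
Let $E_k(z)=\prod_{j\neq k}(1+z/\lambda_j)$. Its Taylor coefficients are nonnegative and bounded by those of $\sinh\sqrt z/\sqrt z=\sum_lz^l/(2l+1)!$. Therefore $\psi_k=E_k(\partial_t)[\chi(\cdot/T)]$ is well defined, is supported in $T\supp\chi$, and satisfies
\[
\Vert\psi_k\Vert_{C^\sigma}\leq C_\sigma T^{-\sigma}\sum_{l\geq0}\frac{(C/T)^l}{(l!)^{1/2}}\leq C_\sigma T^{-\sigma}e^{C/T^2}.
\]
Moreover, $\int e^{\lambda_jt}\psi_k\dd t=E_k(-\lambda_j)\int e^{\lambda_jt}\chi(t/T)\dd t$. This vanishes for $j\neq k$. For $j=k$ its modulus is at least $cTe^{\lambda_kT/2}$, because $|E_k(-\lambda_k)|=1/2$. The control
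\[
u=-\sum_{k\notin K}\frac{\langle y_0,\varphi_k\rangle}{\langle\mu,\varphi_k\rangle\int e^{\lambda_kt}\psi_k\dd t}\,\psi_k
\]
has the required properties, since $\sum_ke^{Ck-\lambda_kT/2}\leq e^{C/T}$ with a larger $C$.
\end{proof}

\subsection{Contraction and iteration}

Set $M=\exp(L\log^2L)$ and $\eps_n=\exp(-L\log^3L)$.

\begin{proposition}\label{prop:step}
Let $n$ be large and $0<\eps\leq\eps_n$. In case {\rm(I)}, assume also that $\eps\geq e^{-L^2}$. If $\Vert y_0\Vert_X\leq\eps$, there exist $T'\leq2L^{-1/6}$ and $u\in C_c^\infty(0,T')$ such that, for all $\sigma$,
\[
\Vert y(T')\Vert_X\leq e^{-L/2}\eps,\qquad\sup_{[0,T']}\Vert y\Vert_X\leq C\sqrt{M\eps},\qquad\Vert u\Vert_{C^\sigma}\leq C_\sigma e^{3\sigma L}\sqrt{M\eps}.
\]
\end{proposition}

\begin{proof}
Put $a=\sqrt{M\eps}$ and $J=\dim\cK_N\leq CL^{9/5}$.

\textbf{Step 1.} \textit{A train of pulses.} By Lemma \ref{lem:pulse} and Carath\'eodory's theorem,
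\[
-Py_0=\sum_{i=0}^Jp_iZ(\omega_i),\qquad p_i\geq0,\qquad\sum_ip_i=4e^{L/10}\eps ,
\]
for some $\omega_i\in\Omega_L$. On $[0,\tau']$, where $\tau'=(J+1)\tau$, we apply the control
\[
u(t)=\sum_{i=0}^Ja_iv_{\omega_i}(t-i\tau),\qquad a_i=(p_i\omega_i^m/\tau)^{1/2}\leq a .
\]
It satisfies the announced bound. By Lemma \ref{lem:pulse}, on $[i\tau,(i+1)\tau]$ we have $y_1(t)=a_iy^{\omega_i}(t-i\tau)+O(L^C\delta_La)$ in $X$, and $\Vert y_1(\tau')\Vert_X\leq L^C\delta_La$. Consequently,
\[
Py_2(\tau')=\sum_{i=0}^Ja_i^2\int_0^\tau e^{-(\tau'-i\tau-t)A}Q_{\omega_i}(t)\dd t+O(L^C\delta_La^2).
\]
On $\cK_N$, the semigroup in this formula is $\mathrm{Id}+O(L^Ce^{-L})$. With the bound on $Q_\omega$, we obtain
\[
Py_2(\tau')=-Py_0+O(L^Ce^{-4L/5}\eps).
\]
Next, $\Vert P_\cK y_1(\tau')\Vert_X\leq e^{-L}\eps$. In case (II) this term is zero, and in case (I) the bound follows from $\eps\geq e^{-L^2}$. Finally, $a^3\leq e^{-L}\eps$ because $\eps\leq\eps_n$. Lemma \ref{lem:expansion} now gives
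\begin{equation}\label{eq:after}
\Vert Py(\tau')\Vert_X\leq L^Ce^{-4L/5}\eps,\qquad\Vert P_\cK y(\tau')\Vert_X\leq Ca^2,\qquad\Vert y(\tau')\Vert_X\leq b:=Ca^2+L^C\delta_La .
\end{equation}

\textbf{Step 2.} \textit{Dissipation.} Let $T'=\tau'+L^{-1/6}$. On $[\tau',T']$ we take $u=0$ in case (I). In case (II) we take the control given by Lemma \ref{lem:linear} for the state $y(\tau')$. Its $C^\sigma$ norm is at most $C_\sigma e^Lb\leq C_\sigma a$. In both cases, Lemma \ref{lem:expansion} yields
\[
y(T')=e^{-L^{-1/6}A}P_\cK y(\tau')+O(e^{2L}b^2)\quad\text{in }X .
\]
The remainder is $O(e^{-L}\eps)$. The modes in $\cK_N$ are bounded by the first estimate in \eqref{eq:after}. The other modes contribute at most $CM\eps\exp(-\pi^2N^2L^{-1/6})\leq e^{-L}\eps$, since $\pi^2N^2L^{-1/6}\geq L^{31/30}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:test}]
Given a level $n$ and a bound $\eps\in(\eps_{n+1},\eps_n]$, consider the following schedule. At each step, replace $\eps$ by $e^{-L_n/2}\eps$, and pass to level $n+1$ as soon as $\eps\leq\eps_{n+1}$. At level $n$, the bound always lies in $(\eps_{n+1},\eps_n]\subset[e^{-L_n^2},\eps_n]$, and there are at most $C\log^3L_n$ steps. Choose $n_*$ large enough that
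\[
\sum_{n\geq n_*}2CL_n^{-1/6}\log^3L_n<T,
\]
and assume that $0<\Vert y_0\Vert_X\leq\eps_{n_*}$.

In case (I), start the schedule from $\eps=\Vert y_0\Vert_X$, and apply Proposition \ref{prop:step} at each step. At level $n$, we have $\eps\leq\min(\eps_n,\Vert y_0\Vert_X)$, so the control satisfies
\[
\Vert u\Vert_{C^\sigma}\leq C_\sigma e^{3\sigma L}M^{1/2}\eps_n^{1/2-\gamma}\,\Vert y_0\Vert_X^\gamma .
\]
In case (II), start the schedule from $\eps_{n_*}$, and multiply all the bounds by $\Vert y_0\Vert_X/\eps_{n_*}\leq1$. This is allowed, since Proposition \ref{prop:step} then requires no lower bound on $\eps$. At level $n$, we obtain
\[
\Vert u\Vert_{C^\sigma}\leq C_\sigma e^{3\sigma L}M^{1/2}(\eps_n/\eps_{n_*})^{1/2}\,\Vert y_0\Vert_X^{1/2}.
\]
In both estimates, the prefactor tends to $0$ as $n\to\infty$. The steps accumulate at a time $T^*<T$, where $y$ and all derivatives of $u$ tend to $0$. We extend $y$ and $u$ by zero after $T^*$.
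\end{proof}

\section{Encoding many directions in one frequency band}\label{sec:coding}

Our profiles will have symbols that are discrete convolutions in the variable $\log\nu$. The following lemma chooses the coefficients. Put $\eta=\exp(-L^{0.96})$.

\begin{lemma}\label{lem:coding}
Let $\kappa\in(0,1/20]$ and $C_0>0$. Let $w\in C^1(\R;\R)$ satisfy $|w(t)|+|w'(t)|\leq Ce^{-\kappa|t|}$. Assume that, for large $L$,
\begin{equation}\label{eq:good}
\operatorname{meas}\{\theta\in[1,L^{0.95}]:\ |\hat w(\theta)|\geq\eta\}\geq\tfrac12L^{0.95}.
\end{equation}
Set $h=e^{-\kappa L}$, and $s_i=L+ih$ for the integers $0\leq i\leq3L/h$. If $L$ is large and $J\leq C_0L^{9/5}$, there are numbers $c_{ij}\in[-1,1]$, $1\leq j\leq J$, with the following property. For every $\xi\in\R^J$, there is $\omega\in\Omega_L$ such that
\[
h\sum_{i,j}c_{ij}\,w(\log|\nu|-s_i)\,\xi_j\geq\frac\eta5|\xi|_\infty\qquad\text{for all }\nu\in I_\omega .
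\]
\end{lemma}

\begin{proof}
A maximal $L^{-0.9}$-separated subset of the set in \eqref{eq:good} has at least $\frac14L^{1.85}\geq J$ elements. Pick $\theta_1,\dots,\theta_J$ among them, and define
\[
c_j(s)=\eta\operatorname{Re}\frac{e^{\ii\theta_js}}{\hat w(\theta_j)},\qquad c_{ij}=c_j(s_i).
\]
Then $|c_j|\leq1$, $|c_j'|\leq L$, and $\int c_j(s)w(t-s)\dd s=\eta\cos(\theta_jt)$. Comparing this integral with its Riemann sum gives
\begin{equation}\label{eq:riemann}
h\sum_ic_{ij}w(t-s_i)=\eta\cos(\theta_jt)+O(Le^{-\kappa L})\qquad\text{for }t\in[2L-1,3L+1].
\end{equation}

We may assume that $|\xi|_\infty=|\xi_{j_0}|=1$. Set $F(t)=\sum_j\xi_j\cos(\theta_jt)$. Let $\psi$ be a smooth probability density supported in $[2,3]$, and consider the nonnegative measure
\[
\dd\pi(t)=\big(1+\xi_{j_0}\cos(\theta_{j_0}t)\big)L^{-1}\psi(t/L)\dd t .
\]
Since $\hat\psi(L\theta)=O(L^{-2})$ for $|\theta|\geq L^{-0.9}$, its mass is $1+o(1)$ and $\int F\dd\pi=\frac12+O(JL^{-2})$. Thus $F(t_0)\geq1/3$ for some $t_0\in[2L,3L]$.

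Take $\omega=e^{t_0}$. For $\nu\in I_\omega$, one has $|\log|\nu|-t_0|\leq2e^{-L/2}$. As $|F'|\leq JL$, it follows that $F(\log|\nu|)\geq1/4$. We conclude by \eqref{eq:riemann}, because $JLe^{-\kappa L}=o(\eta)$.
\end{proof}

\section{Smooth profiles}\label{sec:smooth}

\subsection{Model pairs}

Fix a nonzero smooth radial function $f$ with zero mean, supported in the unit ball of $\R^{\min(d,2)}$. A \emph{model pair} $(\alpha,\beta)$ of fields on $\R^d$ is one of the following.
\begin{itemize}
\item If $d=1$: $\alpha=f$ and $\beta=f(\cdot-3)$.
\item If $d=2$: $\alpha=\nabla^\perp f$ and $\beta=\alpha(\cdot-3e)$, where $e=e_1$ or $e=\tilde e:=(e_1+e_2)/\sqrt2$.
\item If $d=3$: $\alpha(x)=e\,f(\dist(x,\R e))$ and $\beta(x)=e'f(\dist(x,3e''+\R e'))$. Here $f$ is viewed as a function of the radius, $e''=e\times e'/|e\times e'|$, and $(e,e')$ is one of
\[
(e_1,e_2),\quad(e_1,e_3),\quad(e_2,e_3),\quad(e_1,\tilde e),\quad(e_2,\tilde e).
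\]
\end{itemize}
Let $\Sigma$ be a symmetric $d\times d$ matrix, traceless if $d\geq2$. We associate with each model pair the linear form $\mathfrak l(\Sigma)$ equal to $\Sigma$, $e\cdot\Sigma e$ or $e\cdot\Sigma e'/|e\times e'|$, for $d=1$, $2$ or $3$ respectively. In each dimension, these forms together determine $\Sigma$. We write $R_\zeta=(\ii\zeta-\Delta)^{-1}$ on $\R^d$.

\begin{lemma}\label{lem:model}
If $|\zeta|,|\zeta'|\in[\zeta_0/2,2\zeta_0]$ with $\zeta_0>0$, then
\begin{equation}\label{eq:modelbound}
\int_{\R^d}(1+|x|)\,|R_\zeta\alpha|\,|R_{\zeta'}\beta|\dd x\leq C\zeta_0^{-4}e^{-c\sqrt{\zeta_0}}.
\end{equation}
There is a real function $W$ on $(0,\infty)$, depending only on $d$ and $f$, such that
\begin{equation}\label{eq:W}
\int_{\R^d}R_\zeta\alpha\cdot\Sigma R_{-\zeta}\beta\dd x=W(|\zeta|)\,\mathfrak l(\Sigma).
\end{equation}
For each $m\geq6$, the function $w_m(t)=e^{mt}W(e^t)$ satisfies the assumptions of Lemma \ref{lem:coding} with $\kappa=1/20$.
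\end{lemma}

\begin{proof}
\textbf{Step 1.} \textit{Decay.} The supports of $\alpha$ and $\beta$ are at distance at least $1$, and the two axes are not parallel if $d=3$. Hence $\dist(x,\supp\alpha)+\dist(x,\supp\beta)\geq c(1+|x|)$. Lemma \ref{lem:resolvent} then gives \eqref{eq:modelbound}.

\textbf{Step 2.} \textit{Computation of $W$.} Write $\hat f(r)$ for the radial Fourier transform of $f$. Plancherel's theorem gives \eqref{eq:W} with
\[
W(\zeta)=\int_0^\infty\frac{\rho(r)}{\zeta^2+r^4}\dd r,\qquad
\rho(r)=\begin{cases}\frac1\pi|\hat f(r)|^2\cos(3r)&\text{if }d\in\{1,3\},\\[2pt] \frac1{2\pi}|\hat f(r)|^2r^3J_2(3r)&\text{if }d=2.\end{cases}
\]
For $d=3$, we first integrate along the plane spanned by $e$ and $e'$. This produces the Jacobian $1/|e\times e'|$ and reduces the computation to dimension one. For $d=2$, we write $\xi=r(\cos\vartheta\,e+\sin\vartheta\,e^\perp)$ and use
\[
\xi^\perp\cdot\Sigma\xi^\perp=-r^2\big(\cos2\vartheta\;e\cdot\Sigma e+\sin2\vartheta\;e\cdot\Sigma e^\perp\big),\qquad\int_0^{2\pi}\cos2\vartheta\cos(3r\cos\vartheta)\dd\vartheta=-2\pi J_2(3r),
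\]
where $J_2$ is the Bessel function. Since $\rho\not\equiv0$ and the Stieltjes transform is injective, $W\not\equiv0$.

By $\partial_\zeta R_\zeta=-\ii R_\zeta^2$ and Lemma \ref{lem:resolvent}, the argument of Step 1 also gives
\begin{equation}\label{eq:Wbound}
|W(\zeta)|+\zeta|W'(\zeta)|\leq C\zeta^{-4}e^{-c\sqrt\zeta}.
\end{equation}
In particular, $|w_m|+|w_m'|\leq C_me^{-|t|}$.

\textbf{Step 3.} \textit{Proof of \eqref{eq:good}.} By \eqref{eq:Wbound}, the function $g=\hat w_m\not\equiv0$ is holomorphic in $\{\operatorname{Im}\theta>-1\}$ and bounded on $\R$. On the upper half-circle of radius $R\geq2$, it satisfies $\log|g|\leq C_mR\log R$. Carleman's formula \cite[Lecture 24]{Levin}, in which the sum over the zeros is nonnegative, gives
\[
\frac1{2\pi}\int_1^R\Big(\frac1{\theta^2}-\frac1{R^2}\Big)\log|g(\theta)g(-\theta)|\dd\theta+\frac1{\pi R}\int_0^\pi\log|g(Re^{\ii\vartheta})|\sin\vartheta\dd\vartheta\geq-C_m .
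\]
Taking $R=2L^{0.95}$, we obtain $\int_1^{L^{0.95}}\theta^{-2}\log^-|g(\theta)|\dd\theta\leq C_m\log L$. So the set of $\theta\in[1,L^{0.95}]$ where $|g(\theta)|<\eta$ has measure at most $C_mL^{1.9-0.96}\log L=o(L^{0.95})$.
\end{proof}

\subsection{Definition of the profile}

The profile is a sum of \emph{stages} $\mu_n$, $n\geq n_0$. It depends on a nondecreasing sequence of integers $m_n\geq6$ with $m_n\to\infty$ and $m_n\leq\log L_n$. We shall need finitely many conditions of the form ``$L_n$ is large in terms of $m_n$''. They all hold if $n_0$ is large and $m_n$ grows slowly enough. We describe stage $n$, writing $m=m_n$.

\medskip\noindent\textit{Sampling points.} Let $\mathbf v=e_1$ if $d\leq2$, and $\mathbf v=(1,2,1)$ if $d=3$. An index $j$ consists of a model pair and a point
\[
z_j\in L^{-1}\mathbf v+L^{-2}\{0,1,\dots,2N\}^d .
\]
There are $J\leq CL^{9/5}$ indices. Set $\Lambda_j\varphi=\mathfrak l(\cS\varphi(z_j))$, where $\mathfrak l$ is the form attached to the pair.

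Up to a unimodular factor, a trigonometric polynomial of degree $N$ in one variable is a polynomial of degree $2N$ in $e^{\ii\pi x}$. By Lagrange interpolation, its supremum is at most $(2N+1)(2L^2)^{2N}$ times its maximum over $2N+1$ consecutive points with spacing $L^{-2}$. We apply this to $\cS\varphi$ in each variable and obtain
\begin{equation}\label{eq:sampling}
\max_j|\Lambda_j\varphi|\geq\exp(-L^{0.7})\Vert\varphi\Vert\qquad\text{for }\varphi\in F_N .
\end{equation}

\medskip\noindent\textit{Blocks.} Let $h$, $s_i$ and $c_{ij}$ be given by Lemma \ref{lem:coding}, with $w=w_m$ and $\kappa=1/20$. A \emph{block} is a couple $(i,j)$. There are at most $e^{L/15}$ blocks, and we number them $b=1,2,\dots$. The block $b=(i,j)$ has size and center
\[
\ell_b=e^{-s_i/2}\in[e^{-2L},e^{-L/2}],\qquad x_b=z_j+b\,e^{-L/8}\mathbf v .
\]
Note that $|x_b-z_j|\leq e^{-L/20}$. With the model pair $(\alpha,\beta)$ of the index $j$, we set
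\[
\alpha_b=\big(h\ell_b^{2m-4-d}\big)^{1/2}\alpha\Big(\frac{\cdot-x_b}{\ell_b}\Big),\qquad\beta_b=c_{ij}\big(h\ell_b^{2m-4-d}\big)^{1/2}\beta\Big(\frac{\cdot-x_b}{\ell_b}\Big).
\]
If $d\geq2$, let $\alpha_b^\sharp$ and $\beta_b^\sharp$ be the sums of the distinct translates of $\alpha_b$ and $\beta_b$ by $2\Z^d$. If $d=1$, let $\alpha_b^\sharp$ be the $\frac2q$-periodization of $\alpha_b(x)-\alpha_b(-x)$, and let $\beta_b^\sharp$ be the $\frac2{q+1}$-periodization of $\beta_b(x)-\beta_b(-x)$. These fields belong to $D(A^\infty)$, and we call them \emph{atoms}. We set $\mu_n=\sum_b(\alpha_b^\sharp+\beta_b^\sharp)$.

\begin{lemma}\label{lem:geometry}
The supports of the atoms have the following properties.
\begin{enumerate}
\item Atoms of distinct blocks of stage $n$ are at distance at least $ce^{-L_n/8}$. An atom of stage $n$ is at distance at least $c/L_n$ from all atoms of later stages.
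\item The two atoms of a block $b$ of stage $n$ are at distance at least $\ell_b$. Let $r=e^{-L_n/4}$. If $x\in\T^d$ is at distance at least $r$ from $x_b$, and also from $-x_b$ when $d=1$, then the sum of the distances from $x$ to these two atoms is at least $cr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal N=\{e_1\}$ if $d\leq2$, and $\mathcal N=\{e_1,e_2,e_3,e_1-e_2\}$ if $d=3$. For $\mathbf n\in\mathcal N$, we have $1\leq|\mathbf n\cdot\mathbf v|\leq2$. For distinct blocks $b,b'$ of stage $n$,
\[
\mathbf n\cdot(x_b-x_{b'})\in L^{-2}\Z+(b-b')e^{-L/8}\,\mathbf n\cdot\mathbf v .
\]
The last term has modulus between $e^{-L/8}$ and $L^{-2}/2$, so $|\mathbf n\cdot(x_b-x_{b'})|\geq e^{-L/8}$. If $b'$ belongs to a stage $n'>n$, then $\mathbf n\cdot(x_b-x_{b'})=(L_n^{-1}-L_{n'}^{-1})\,\mathbf n\cdot\mathbf v+O(L_n^{-7/5})$, which has modulus at least $1/(2L_n)$. All the centers lie within $C/L_{n_0}$ of the origin.

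If $d=2$, both assertions follow. If $d=3$, any two of the directions $e_1,e_2,e_3,\tilde e$ are orthogonal to a common $\mathbf n\in\mathcal N$. On an atom of block $b$ with such a direction, $\mathbf n\cdot x$ stays within $C\ell_b$ of $\mathbf n\cdot x_b$ modulo $2$. This gives the first assertion. For the second, the axes of the two atoms lie in parallel planes at distance $3\ell_b$. Moreover, for each of our five pairs, the closed geodesics $x_b+\R e$ and $x_b+\R e'$ meet only at $x_b$ in $\T^3$, and they cross at a fixed angle.

If $d=1$, the atoms of block $b$ lie within $4\ell_b$ of $\pm x_b+\frac2q\Z$ and of $\pm x_b+\frac2{q+1}\Z$ respectively. Both lattices are contained in $\frac2{q(q+1)}\Z$, and their intersection is $2\Z$. Since $x_b\geq1/L_n$, both assertions follow.
\end{proof}

The supports being disjoint, $\Vert\mu_n\Vert_{C^l}\leq C_le^{-L_n/2}$ as soon as $m_n\geq l+5$. Hence $\sum_n\mu_n$ converges in $D(A^\infty)$. If $d\geq2$, we set
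\[
\mu=\sum_{n\geq n_0}\mu_n\qquad\text{and}\qquad\cK=H .
\]

\medskip\noindent\textit{Two more atoms when $d=1$.} We still have to ensure the lower bound in (II). Choose distinct quadratic irrationals $x',x''\in(0,\frac1{q(q+1)})$. Let $g(x)=(g_0*g_0)(x)/(1+x^2)$, where $g_0\neq0$ is real, even and smooth, with very small support. The transform $\hat g$ is a positive multiple of $\hat g_0^2*e^{-|\cdot|}$, so $\hat g(\xi)\geq ce^{-|\xi|}$.

Let $\mu'$ be the $\frac2q$-periodization of $g(x-x')-g(x+x')$. Define $\mu''$ in the same way with $q+1$ and $x''$. If $n_0$ is large, these two atoms are at a positive distance from each other and from all the others. One has
\[
\langle\mu',\varphi_k\rangle=2q\,\hat g(k\pi)\sin(k\pi x')\,\mathbf 1_{q\mid k},\qquad|\sin(k\pi x')|\geq c/k,
\]
and similarly for $\mu''$. Thus $r_k:=\max(|\langle\mu',\varphi_k\rangle|,|\langle\mu'',\varphi_k\rangle|)\geq ce^{-Ck}$ for $k\notin K$. Set
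\[
\mu=c'\mu'+c''\mu''+\sum_{n\geq n_0}\mu_n,\qquad(c',c'')\in[0,1]^2 .
\]
For $k\notin K$, the parameters for which $|\langle\mu,\varphi_k\rangle|<k^{-2}r_k$ form a set of measure at most $2k^{-2}$. Those for which $\langle\mu,\varphi_k\rangle=0$ form a null set. By the Borel--Cantelli lemma, we can fix $(c',c'')$ so that $|\langle\mu,\varphi_k\rangle|\geq ce^{-Ck}$ for all $k\notin K$. For $k\in K$, every atom is orthogonal to $\varphi_k$ by periodicity. We are therefore in case (II).

\subsection{Estimate of the symbol}

\begin{proposition}\label{prop:symbol}
Let $n$ be large and $m=m_n$. Let $\varphi\in\cK_N$ be a unit vector, $\omega\in\Omega_L$, and $\nu,\nu'\in I_\omega$. Then $|G_\varphi(\nu,\nu')|\leq C_mL^C\omega^{-m}$, and
\begin{equation}\label{eq:main}
|\nu|^mG_\varphi(\nu,-\nu)=k_d\,h\sum_{i,j}c_{ij}\,w_m(\log|\nu|-s_i)\,\Lambda_j\varphi+O\big(C_mL^Ce^{-L/20}\big),
\end{equation}
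where $k_1=4$ and $k_2=k_3=2$. The constant $C_m$ depends on the sequence $(m_n)$ only through $m$.
\end{proposition}

\begin{proof}
Write $\mu$ as the sum of $\mu_{>n}=\sum_{n'>n}\mu_{n'}$ and of the other atoms, of which there are at most $e^L$. All these pieces are bounded by $C$. We expand $G_\varphi$ bilinearly. Call a term \emph{negligible} if it is $O(\exp(-e^{L/4}))$. The sum of all negligible terms is $O(e^{-L}\omega^{-m})$.

\textbf{Step 1.} \textit{Separated pieces.} We have $\sqrt\omega\geq e^L$. By Lemma \ref{lem:resolvent}, two pieces whose supports are at distance at least $ce^{-L/2}$ give a negligible term. Blocks of earlier stages have size at least $e^{-L/3}$. By Lemma \ref{lem:geometry}, only three kinds of terms remain: an atom with itself, $\mu_{>n}$ with itself, and the two atoms of a block of stage $n$.

\textbf{Step 2.} \textit{An atom with itself.} If $d=1$, the product of the two resolvents has period $\frac2q$ or $\frac2{q+1}$. It is therefore orthogonal to $\cS\varphi$, since $\varphi\in\cK$.

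If $d=3$, both resolvents are of the form $e$ times a function invariant along $e$. As $e\cdot(\cS\varphi)e=(e\cdot\nabla)(e\cdot\varphi)$, the term vanishes.

If $d=2$, work on the period square centered at the vortex. Up to negligible errors, we may drop the other translates and restrict the integral to the unit disc. In polar coordinates, both resolvents are then of the form $e_\vartheta$ times a radial function. On each circle of radius $r$,
\[
\int_0^{2\pi}e_\vartheta\cdot(\cS\varphi)e_\vartheta\dd\vartheta=\frac1r\int_0^{2\pi}\varphi\cdot e_r\dd\vartheta=0,
\]
because $\operatorname{div}\varphi=0$. So the term is negligible.

\textbf{Step 3.} \textit{Later stages.} Their blocks satisfy $\ell_b^2\leq e^{-6L}$ and $m_{n'}\geq m$. Hence $\Vert\mu_{>n}\Vert_{L^\infty}^2\leq Ce^{-6L(m-7/2)}$. The term of $\mu_{>n}$ with itself, multiplied by $\omega^m$, is at most
\[
L^C\omega^{m-2}e^{-6L(m-7/2)}\leq L^Ce^{-3L(m-5)}\leq e^{-L}.
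\]

\textbf{Step 4.} \textit{The two atoms of a block $b=(i,j)$ of stage $n$.} Use Lemma \ref{lem:resolvent} and the second part of Lemma \ref{lem:geometry}. Up to a negligible error, we may restrict the integral to the ball of radius $e^{-L/4}$ around $x_b$, drop all the other copies of $\alpha_b$ and $\beta_b$, and then extend the integral to $\R^d$. If $d=1$, there is an equal contribution from $-x_b$, since $\cS\varphi$ is even. After rescaling, the integral around $x_b$ becomes
\[
c_{ij}\,h\,\ell_b^{2m}\int_{\R^d}R_{\nu\ell_b^2}\alpha\cdot\cS\varphi(x_b+\ell_bx)\,R_{\nu'\ell_b^2}\beta\dd x .
\]
There is a second such term, with $\nu$ and $\nu'$ exchanged.

Put $\zeta_i=\omega e^{-s_i}=\omega\ell_b^2$. By \eqref{eq:modelbound}, each term is bounded by $L^C\omega^{-m}h\,\zeta_i^{m-4}e^{-c\sqrt{\zeta_i}}$. Since $h\sum_i\zeta_i^{m-4}e^{-c\sqrt{\zeta_i}}\leq C_m$, summing over $i$ and $j$ gives the first assertion.

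Now take $\nu'=-\nu$. We have
\[
|\cS\varphi(x_b+\ell_bx)-\cS\varphi(z_j)|\leq L^Ce^{-L/20}(1+|x|).
\]
By \eqref{eq:modelbound} again, replacing the strain by $\cS\varphi(z_j)$ costs $O(C_mL^Ce^{-L/20}\omega^{-m})$ in total. By \eqref{eq:W}, each term then equals
\[
c_{ij}h\,\ell_b^{2m}W(|\nu|\ell_b^2)\,\Lambda_j\varphi=|\nu|^{-m}c_{ij}h\,w_m(\log|\nu|-s_i)\,\Lambda_j\varphi .
\]
Since $(|\nu|/\omega)^m=1+o(1)$, this proves \eqref{eq:main}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:burgers} and \ref{thm:ns}}

\textbf{Step 1.} \textit{Controllability.} We may assume that $C_{m_n}\leq L_n$ and that $T\leq1$. Proposition \ref{prop:symbol} gives (H1). Apply Lemma \ref{lem:coding} with $\xi_j=\Lambda_j\varphi$, and use \eqref{eq:sampling}. For some $\omega\in\Omega_L$, the sum in \eqref{eq:main} is at least $\frac15\exp(-L^{0.96}-L^{0.7})$ on $I_\omega$. This dominates the error term and gives (H2). So Theorem \ref{thm:test} applies.

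If $d\geq2$, we let the system evolve freely on $[0,T/2]$. By Lemma \ref{lem:smoothing}, the state is then $O(\Vert y_0\Vert_E)$ in $X$, and we apply Theorem \ref{thm:test}. If $d=2$, the profile is supported within $C/L_{n_0}$ of the origin, and a translation moves it into any prescribed disc.

If $d=1$, we let the system evolve freely on $[0,T/3]$ and use Lemma \ref{lem:linear} on $[T/3,2T/3]$. This control has size $O(\Vert y_0\Vert)$ in each $C^\sigma$. By Lemmas \ref{lem:expansion} and \ref{lem:smoothing},
\[
\Vert y(2T/3)\Vert_X\leq C_T\big(\Vert P_\cK y_0\Vert+\Vert y_0\Vert^2\big).
\]
Theorem \ref{thm:test} with $\gamma=1/2$ gives the announced cost.

\textbf{Step 2.} \textit{Lie brackets.} Every bracket is a linear combination of expressions obtained from $\mu$ by repeated application of $A$ and $B$. The vectors $A^l\mu$ occur among the brackets, up to sign. Products of derivatives of distinct atoms vanish.

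Let $d\geq2$. Powers of $A$ map a radial vortex to a radial vortex with the same center, and a jet to a jet with the same axis. The form $B$ vanishes on two concentric radial vortices and on two parallel jets. Hence $B(A^l\mu,A^{l'}\mu)=0$ for all $l,l'$, and the brackets span the same space as $(A^l\mu)_{l\geq0}$. This space is orthogonal to all lost directions.

Let $d=1$. Write $\mu$ as the sum of its $\frac2q$-periodic atoms and of its $\frac2{q+1}$-periodic atoms. The operators $A$ and $B$ are local and preserve each period. So every bracket is the sum of a $\frac2q$-periodic function and a $\frac2{q+1}$-periodic function, and is orthogonal to $\cK$. \qed

\section{Rough profiles and global controllability}\label{sec:rough}

We now prove Theorem \ref{thm:global}. Fix $0<\kappa<\min(s/2,1/20)$, and take
\[
\cK=H,\qquad m=2-2\kappa,\qquad w(t)=\frac{e^{mt}}{1+e^{2t}} .
\]
One has $\hat w(\theta)=\frac\pi2/\sin\big(\frac\pi2(m-\ii\theta)\big)$, so $|\hat w(\theta)|\geq e^{-\pi|\theta|/2}$. Therefore Lemma \ref{lem:coding} applies to $w$ and $\kappa$.

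\subsection{Definition of the profile and local controllability}

If $d\geq2$, let $e$ range over the vectors $e_l$ and $(e_l+e_{l'})/\sqrt2$, $l<l'$. The matrices $e\otimes e$ span the symmetric matrices. For each $e$, fix a nonzero $\xi\in\Z^d$ orthogonal to $e$. If $d=1$, let $e=\xi=1$.

A \emph{type} is a triple $j=(e,k,\vartheta)$, with $k\in\Z^d\setminus\{0\}$ and $\vartheta\in\{0,\pi/2\}$. We allow only $\vartheta=0$ if $d=1$. Define a trigonometric polynomial $g_j\in H$ by
\[
\langle g_j,\varphi\rangle=\Lambda_j\varphi:=\int_{\T^d}e\cdot(\cS\varphi)e\,\cos(\pi k\cdot x-\vartheta)\dd x .
\]
There are $J\leq CN^d$ types with $|k|_\infty\leq N$. By Parseval's identity, they satisfy
\begin{equation}\label{eq:sampling2}
\max_j|\Lambda_j\varphi|\geq cN^{-d/2}\Vert\varphi\Vert\qquad\text{for }\varphi\in F_N .
\end{equation}
In particular, the corresponding $g_j$ span $F_N$.

The \emph{pair of type $j$ at scale $r$} is
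\[
\alpha=e\sin(\pi p\,\xi\cdot x),\qquad\beta=\Pi\big[e\sin(\pi(p\xi+k)\cdot x-\vartheta)\big],
\]
where $p=\lfloor r/(\pi|\xi|)\rfloor$ and $\Pi$ is the orthogonal projection onto $H$. Suppose that $r\geq C(N+|k|)$. Both fields are eigenfunctions of $A$, with eigenvalues $r^2(1+O(|k|/r))$, and $\Pi$ changes $e$ by $O(|k|/r)$. For $\varphi\in F_N$,
\begin{equation}\label{eq:waves}
\int\alpha\cdot(\cS\varphi)\alpha=\int\beta\cdot(\cS\varphi)\beta=0,\qquad2\int\alpha\cdot(\cS\varphi)\beta=\Lambda_j\varphi+O\big(|k|r^{-1}\Vert\cS\varphi\Vert\big).
\end{equation}

For each $n\geq n_0$, number the types with $|k|_\infty\leq N$ from $1$ to $J$. Let $h$, $s_i$ and $c_{ij}$ be given by Lemma \ref{lem:coding}. Stage $n$ is the sum of the following terms.
\begin{itemize}
\item The \emph{regular blocks} $h^{1/2}e^{\kappa s_i}(\alpha+c_{ij}\beta)$, where $(\alpha,\beta)$ is the pair of type $j$ at scale $e^{s_i/2}+je^{L/4}$.
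\item One \emph{isolated block} $e^{5\kappa L}(\alpha\pm\beta)$, where $(\alpha,\beta)$ is a pair at scale $e^{5L/2}$ with $|k|_\infty\leq N$.
\end{itemize}
We choose the isolated blocks so that every combination of a type and a sign occurs for infinitely many $n$. Let $\mu$ be the sum of all stages. It belongs to $H^{-s'}$ for every $s'>2\kappa$, hence to $H^{-s}\cap H^{-1/8}$. It has $O(r^{3\kappa})$ Fourier modes of modulus at most $r$, which proves the assertion on lost directions.

Let $\varphi\in F_N$ be a unit vector, $\omega\in\Omega_L$ and $\nu,\nu'\in I_\omega$. The wave vectors of a regular block of stage $n$ differ in modulus by at least $ce^{L/4}$ from those of any other block. So this block interacts only with itself in $G_\varphi$. For the same reason, the sum $\mu_-$ of the earlier stages does not interact with the sum $\mu_+$ of the isolated block of stage $n$ and the later stages. The contributions of $\mu_-$ and $\mu_+$, multiplied by $\omega^m$, are bounded by
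\[
L^C\omega^{m-2}\Vert\mu_-\Vert^2\leq L^Ce^{-4\kappa L}e^{2\kappa L}\qquad\text{and}\qquad L^C\omega^m\Vert A^{-1}\mu_+\Vert^2\leq L^Ce^{3mL}e^{-5mL}.
\]
By \eqref{eq:waves}, the regular block $(i,j)$ contributes at most $L^Che^{2\kappa s_i}/(\omega^2+e^{2s_i})$. When $\nu'=-\nu$, its contribution is
\[
\frac{he^{2\kappa s_i}}{\nu^2+e^{2s_i}}\big(c_{ij}\Lambda_j\varphi+O(L^Ce^{-L/4})\big)=|\nu|^{-m}h\,w(\log|\nu|-s_i)\big(c_{ij}\Lambda_j\varphi+O(L^Ce^{-L/4})\big).
\]
Summing over the blocks, we get $|G_\varphi(\nu,\nu')|\leq L^C\omega^{-m}$ and
\[
|\nu|^mG_\varphi(\nu,-\nu)=h\sum_{i,j}c_{ij}w(\log|\nu|-s_i)\Lambda_j\varphi+O(e^{-\kappa L}).
\]
With Lemma \ref{lem:coding} and \eqref{eq:sampling2}, this gives (H1) and (H2). Local controllability follows from Theorem \ref{thm:test} and Lemma \ref{lem:smoothing}.

\subsection{Large displacements}

\begin{lemma}\label{lem:kick}
Let $y_0\in\cW$, let $j$ be a type, and let $a\in\R$ and $\eps>0$. There exist $\tau_0\leq\eps$ and $u\in C_c^\infty(0,\tau_0)$ such that the solution exists in $C([0,\tau_0];\cW)$ and $\Vert y(\tau_0)-y_0-ag_j\Vert_\cW\leq\eps$.
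\end{lemma}

\begin{proof}
\textbf{Step 1.} \textit{A reference trajectory.} Let $z$ solve
\[
\partial_tz+Az+B(z,z)=F(t):=a\tau_0^{-1}\chi(t/\tau_0)^2g_j,\qquad z(0)=y_0 .
\]
By \eqref{eq:bilinear} in $\cW$, for small $\tau_0$ this solution exists on $[0,\tau_0]$ and is bounded independently of $\tau_0$. Its nonlinear Duhamel term is $O(\sqrt{\tau_0})$. Fix $\tau_0\leq\eps$ so small that $\Vert z(\tau_0)-y_0-ag_j\Vert_\cW\leq\eps/2$.

\textbf{Step 2.} \textit{Exciting an isolated block.} Let $n\to\infty$ along the stages whose isolated block has type $j$ and the sign of $a$. Put
\[
\omega=e^{5L},\qquad u(t)=2\sqrt{|a|/\tau_0}\;\omega^{1-\kappa}\chi(t/\tau_0)\cos(\omega t).
\]
We estimate $\omega^{1-\kappa}Y(\omega)$ in $\cW$. The blocks at smaller wave numbers than the isolated block contribute at most $L^Ch^{-1/2}e^{4\kappa L}\omega^{-\kappa}=L^Ce^{-\kappa L/2}$. The later stages contribute at most $L^Ce^{-6(1-3\kappa/2)L}\omega^{1-\kappa}=L^Ce^{-(1-4\kappa)L}$. Hence
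\[
\omega^{1-\kappa}Y(\omega)=\frac{\alpha\pm\beta}{1+\ii}+o(1)\quad\text{in }\cW,
\]
where $(\alpha,\beta)$ is the pair of the isolated block. Two integrations by parts in time then give
\begin{equation}\label{eq:y1}
y_1(t)=\sqrt{2|a|/\tau_0}\;\chi(t/\tau_0)\cos(\omega t-\pi/4)\,(\alpha\pm\beta)+o(1)\quad\text{in }C([0,\tau_0];\cW).
\end{equation}
In particular, $y_1$ is bounded in this space and $y_1(\tau_0)\to0$ in $\cW$.

\textbf{Step 3.} \textit{Averaging.} Write $\cB(v,v')(t)=\int_0^te^{-(t-t')A}B(v,v')(t')\dd t'$. The error $\varrho=y-y_1-z$ satisfies
\[
\varrho=-\cB(\varrho,\varrho+2y_1+2z)-\Phi,\qquad\Phi=2\cB(y_1,z)+\cB(y_1,y_1)+\int_0^te^{-(t-t')A}F(t')\dd t'.
\]
We claim that $\Phi\to0$ in $C([0,\tau_0];\cW)$. A mode of the product $v\otimes v'$ with wave vector $k'\neq0$ and bounded amplitude contributes $O(1/|k'|)$ to $\cB(v,v')$. Approximate $z$, uniformly in time, by trigonometric polynomials of fixed degree. Then \eqref{eq:y1} and \eqref{eq:bilinear} give $\cB(y_1,z)\to0$.

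Likewise, only the wave vectors $\pm k$ of $(\alpha\pm\beta)\otimes(\alpha\pm\beta)$ contribute to $\cB(y_1,y_1)$ in the limit. By \eqref{eq:waves}, they produce the term $2\cos^2(\omega t-\pi/4)F(t)+o(1)$ in $-B(y_1,y_1)$. This equals $F(t)+\sin(2\omega t)F(t)+o(1)$, and the Duhamel integral of the oscillating term tends to $0$. The claim follows.

By \eqref{eq:bilinear}, as long as $\Vert\varrho\Vert_\cW\leq1$,
\[
\Vert\varrho(t)\Vert_\cW\leq C\int_0^t(t-t')^{-1/2}\Vert\varrho(t')\Vert_\cW\dd t'+o(1),
\]
with $C$ independent of $n$. The singular Gronwall lemma and a continuation argument show that $y$ exists on $[0,\tau_0]$ for large $n$, and that $\varrho\to0$ uniformly. Thus $y(\tau_0)\to z(\tau_0)$ in $\cW$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:global}]
Let $T\leq1$ and $y_0\in E$. After a free evolution of duration at most $T/4$, the state belongs to $\cW$. The $g_j$ span a dense subspace of $\cW$. So finitely many applications of Lemma \ref{lem:kick}, of total duration at most $T/4$, bring the state as close to $0$ in $\cW$ as we wish. A free evolution of duration $T/4$ makes it as small as we wish in $X$, by Lemma \ref{lem:smoothing}. Theorem \ref{thm:test} then steers it to $0$ in time $T/4$.
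\end{proof}

\appendix

\section{Standard estimates}\label{sec:app}

The spaces $H^{7/4}(\T^d)$, $d\leq3$, and the Wiener algebra are stable under products. Since $B$ contains one derivative, for $t\in(0,1]$ and $V\in\{X,\cW\}$ one has
\begin{equation}\label{eq:bilinear}
\Vert e^{-tA}B(y,z)\Vert_V\leq Ct^{-1/2}\Vert y\Vert_V\Vert z\Vert_V .
\end{equation}
Also, $\Vert e^{-tA}\mu\Vert_X\leq Ct^{-15/16}$ for $\mu\in H^{-1/8}$.

\begin{lemma}\label{lem:expansion}
There are $a_0,C>0$ such that the following holds for $T\leq1$. If $\Vert y_0\Vert_X+\Vert u\Vert_{L^\infty}\leq a\leq a_0$, then \eqref{eq:sys} has a unique solution in $C([0,T];X)$. In this space,
\[
\Vert y\Vert\leq Ca,\qquad\Vert y-e^{-tA}y_0-y_1\Vert\leq Ca^2,\qquad\Vert y-e^{-tA}y_0-y_1-y_2\Vert\leq Ca\big(a^2+\Vert y_0\Vert_X\big).
\]
\end{lemma}

\begin{proof}
The first two bounds follow from the contraction principle and \eqref{eq:bilinear}. For the third, write $B(y,y)-B(y_1,y_1)=B(y-y_1,y+y_1)$ and use \eqref{eq:bilinear} again.
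\end{proof}

We use the following classical consequence of the mild solution theory without proof; see for instance \cite{FK} for the method.

\begin{lemma}\label{lem:smoothing}
Let $V\in\{E,\cW\}$ and $u=0$. Every $y_0\in V$ generates a local solution, which is smooth for $t>0$. For fixed $t\in(0,1]$ and $\Vert y_0\Vert_V$ small, this solution exists on $[0,t]$ and satisfies $\Vert y(t)-e^{-tA}y_0\Vert_X\leq C_t\Vert y_0\Vert_V^2$.
\end{lemma}

\begin{lemma}\label{lem:resolvent}
For real $\zeta\neq0$, for $l\in\{1,2\}$ and for every bounded function $g$ on $\R^d$,
\[
|R_\zeta^lg(x)|\leq C|\zeta|^{-l}\Vert g\Vert_{L^\infty}\exp\Big(-\tfrac13\sqrt{|\zeta|}\,\dist(x,\supp g)\Big).
\]
If $g\in H$ is viewed as a periodic field, then $R_\zeta g=(\ii\zeta+A)^{-1}g$.
\end{lemma}

\begin{proof}
Let $\varsigma=e^{-\ii\pi\operatorname{sgn}(\zeta)/4}$. Then $R_\zeta=\varsigma\int_0^\infty e^{-\ii\zeta\varsigma r}e^{\varsigma r\Delta}\dd r$. Its convolution kernel $\Gamma_\zeta$ therefore satisfies
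\[
|\Gamma_\zeta(x)|\leq\int_0^\infty(4\pi r)^{-d/2}\exp\Big(-\frac{|\zeta|r}{\sqrt2}-\frac{|x|^2}{4\sqrt2\,r}\Big)\dd r .
\]
Half of the quantity $|\zeta|r/\sqrt2+|x|^2/(4\sqrt2\,r)$ is at least $\sqrt{|\zeta|}\,|x|/3$. Integrating with the other half gives $\int|\Gamma_\zeta(x)|e^{\sqrt{|\zeta|}|x|/3}\dd x\leq C/|\zeta|$. This weighted norm is submultiplicative under convolution, and the estimate follows. The last assertion is checked on Fourier modes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A.~Agrachev and A.~Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.} 7 (2005).

\bibitem{BM18} K.~Beauchard and F.~Marbach. Quadratic obstructions to small-time local controllability for scalar-input systems. \emph{J. Differential Equations} 264 (2018).

\bibitem{BM20} K.~Beauchard and F.~Marbach. Unexpected quadratic behaviors for the small-time local null controllability of scalar-input parabolic equations. \emph{J. Math. Pures Appl.} 136 (2020). arXiv:1712.09790.

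\bibitem{BMP} K.~Beauchard, F.~Marbach and T.~Perrin. Small-time local control of a Schr\"odinger equation: a negative and a positive quadratic result. arXiv:2501.03882.

\bibitem{Bournissou} M.~Bournissou. Small-time local controllability of the bilinear Schr\"odinger equation, despite a quadratic obstruction, thanks to a cubic term. arXiv:2203.03955.

\bibitem{Chapouly} M.~Chapouly. Global controllability of nonviscous and viscous Burgers-type equations. \emph{SIAM J. Control Optim.} 48 (2009).

\bibitem{CC} J.-M.~Coron and E.~Cr\'epeau. Exact boundary controllability of a nonlinear KdV equation with critical lengths. \emph{J. Eur. Math. Soc.} 6 (2004).

\bibitem{CL} J.-M.~Coron and P.~Lissy. Local null controllability of the three-dimensional Navier--Stokes system with a distributed control having two vanishing components. \emph{Invent. Math.} 198 (2014).

\bibitem{DS} S.~Daneri and L.~Sz\'ekelyhidi. Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 224 (2017).

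\bibitem{DLS} C.~De Lellis and L.~Sz\'ekelyhidi. Dissipative continuous Euler flows. \emph{Invent. Math.} 193 (2013).

\bibitem{FR} H.~Fattorini and D.~Russell. Exact controllability theorems for linear parabolic equations in one space dimension. \emph{Arch. Ration. Mech. Anal.} 43 (1971).

\bibitem{FK} H.~Fujita and T.~Kato. On the Navier--Stokes initial value problem I. \emph{Arch. Ration. Mech. Anal.} 16 (1964).

\bibitem{FI} A.~Fursikov and O.~Imanuvilov. Exact controllability of the Navier--Stokes and Boussinesq equations. \emph{Russian Math. Surveys} 54 (1999).

\bibitem{LR} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20 (1995).

\bibitem{Levin} B.~Ya.~Levin. \emph{Lectures on Entire Functions}. American Mathematical Society, 1996.

\bibitem{M14} F.~Marbach. Small time global null controllability for a viscous Burgers' equation despite the presence of a boundary layer. \emph{J. Math. Pures Appl.} 102 (2014).

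\bibitem{M18} F.~Marbach. An obstruction to small-time local null controllability for a viscous Burgers' equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem{M26} F.~Marbach. Time-iteration methods for controllability. arXiv:2602.19272.

\bibitem{Nagano} T.~Nagano. Linear differential systems with singularities and an application to transitive Lie algebras. \emph{J. Math. Soc. Japan} 18 (1966).

\bibitem{NT} H.-M.~Nguyen and M.-N.~Tran. On the local null controllability of a viscous Burgers' system in finite time. arXiv:2507.07442.

\bibitem{P} T.~Perrin. Integer quadratic obstructions to the local controllability of the Burgers equation. arXiv preprint, July 2026.

\bibitem{Shirikyan} A.~Shirikyan. Approximate controllability of three-dimensional Navier--Stokes equations. \emph{Comm. Math. Phys.} 266 (2006).

\end{thebibliography}

\end{document}
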